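\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cB{\mathcal{B}}
\def\cR{\mathcal{R}}
\def\cN{\mathcal{N}}
\def\Lk{\mathrm{Lk}}

\title{Failure of the strong Novikov conjecture with coefficients
for proper actions on $CAT(0)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a finitely generated group which acts properly on a complete $CAT(0)$-space and whose Baum-Connes assembly map with coefficients is not rationally injective. In particular the group has no $\gamma$-element. It contains a subset which violates the coarse Novikov conjecture and embeds coarsely into a proper $CAT(0)$-space of dimension five. \\

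\noindent
2020MSC: 19K56, 58J22, 20F67, 20F06.
\end{abstract}

\section{Introduction}\label{1}
Let $X$ be a proper metric space. The coarse assembly map
\[
\mu(X):KX_*(X)\to K_*(C^*X)
\]
sends a coarse $K$-homology class to its index in the $K$-theory of the Roe algebra (\cite{HR}). Its rational injectivity for spaces of bounded geometry is known as the coarse Novikov conjecture. For a countable group $G$ and a $G$-$C^*$-algebra $A$, the corresponding map is the Baum-Connes assembly map
\[
\mu_{G,A}:K^{top}_*(G;A)\to K_*(A\rtimes_rG).
\]
Its injectivity for all $A$ is the strong Novikov conjecture with coefficients.

Non-positive curvature is the classical source of injectivity. Following Higson and Roe \cite{HR}, Fukaya and Oguni \cite{FO} proved that $\mu(Y)$ is an isomorphism for every proper Busemann space $Y$, and so for every proper $CAT(0)$-space. They need no bounded geometry. For applications one would like injectivity also for the groups which act properly on $Y$, and for the spaces of bounded geometry which embed coarsely into $Y$.

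Such results are known under further hypotheses. For groups, they cover Hadamard manifolds (\cite{Kas}), Euclidean buildings (\cite{KS91}), bolic spaces of bounded geometry (\cite{KS03}), Hilbert spaces (\cite{HK}) and, rationally and without coefficients, admissible Hilbert-Hadamard spaces (\cite{GWY}). For subspaces, they cover Hadamard manifolds (\cite{SW}) and admissible $\ell^p$-Busemann spaces (\cite{TW}). Each of these theorems restricts either the size of the balls or the shape of the tangent cones.

We ask whether the curvature condition alone is sufficient. Counterexamples to the coarse Novikov conjecture and to the injectivity of $\mu_{G,\mathbb C}$ were recently found in \cite{O1} and \cite{O2}. As far as we know, neither has been realized in a $CAT(0)$-space.

In this paper we show that the answer is negative, both for groups and for subspaces. An isometric action of $G$ is called {\it proper} if $d(y,gy)\to\infty$ as $g\to\infty$.

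\begin{Thm}\label{main}
There exist a finitely generated group $G$ and a subset $X\subset G$, endowed with the word metric of $G$, with the following properties.
\begin{enumerate}
\item[(i)] $G$ acts properly on a complete separable $CAT(0)$-space.
\item[(ii)] $X$ embeds coarsely into a proper $CAT(0)$-space of dimension five.
\item[(iii)] The kernel of $\mu(X)$ contains an element of infinite order.
\item[(iv)] For some separable $G$-$C^*$-algebra $A$, the kernel of $\mu_{G,A}$ contains an element of infinite order. In particular $G$ has no $\gamma$-element.
\end{enumerate}
\end{Thm}

\begin{Rem}
The space $X$ is a half-plane of expanders which grow with the distance from the boundary line. Averaging over the expanders kills the index of the line, while the absence of short loops keeps its homology class alive. This mechanism is that of \cite{O1} and has an antecedent in \cite{HLS}. We need a version of large girth.

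The main new point is (i). We have $G=\Gamma\times\Z$, where $\Gamma$ is a graphical small cancellation group with one infinite relator having cycles at all scales. (Very sparse relators would not do, because lacunary hyperbolic groups satisfy injectivity with coefficients by \cite{AF}.) We metrize the nerve of the relators, known as the Wise complex (see \cite{OP}), by edge lengths which record the overlaps. Earlier $CAT(0)$-metrics of a related kind require a largeness condition depending on the dimension (\cite{JS}) or pieces of length one (\cite{Gui}). Here the dimensions and the pieces are both unbounded. We also use Euclidean cones as in Gromov \cite{Gro} and Kondo \cite{Kon}, and a labelling modelled on that of Osajda \cite{Osa}.
\end{Rem}

\begin{Rem}
The space in (i) is infinite-dimensional and is not proper, and $G$ has torsion. We do not decide whether (iv) can occur for a proper action on a proper $CAT(0)$-space, or with $A=\mathbb C$. The theorem says nothing about maximal completions or about higher signatures.
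\end{Rem}

\section{A graph of large girth with many symmetries}\label{2}
In this section we construct the relator $\cR$ as a covering of a much smaller labelled graph $\cB$. The vertices of both graphs have {\it levels} $k\ge k_0$. The integer $k_0$ is taken large enough for finitely many inequalities below. The letters $c,C$ denote positive constants independent of $k_0$ and of the level. A path is {\it reduced} if it has no backtracking.

Choose elements $\alpha,\beta,\sigma,\tau,\upsilon$ of $SL_2(\Z)$, congruent to $1$ modulo $30$, which freely generate a free group $\Lambda$. The subgroup $\langle\alpha,\beta\rangle$ is Zariski dense. By strong approximation, its closure in $SL_2(\Z_2\times\Z_3\times\Z_5)$ is open. Replacing $\sigma,\tau,\upsilon$ by powers, we may assume that they lie in this closure. For $q$ dividing a power of $30$, let $\Lambda_q$ be the image of $\Lambda$ modulo $q$. We have the following facts.
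\begin{itemize}
\item For $p=2,3,5$, the group $\Lambda_{p^i}$ is a $p$-group of order between $cp^{3i}$ and $p^{3i}$. Hence $\Lambda_q$ is the product of the $\Lambda_{p^i}$ over the prime power factors of $q$.
\item A non-empty reduced word in the five generators which is trivial in $\Lambda_q$ has length at least $c\log q$. Indeed matrix entries grow at most exponentially in the length.
\item The Cayley graphs of the $\Lambda_q$ with respect to $\alpha,\beta$ have a uniform spectral gap. This is the theorem of Bourgain and Varj\'u \cite[Theorem 1]{BV}, which applies to every finitely generated Zariski dense subgroup of $SL_2(\Z)$ and to all moduli.
\end{itemize}

Put $r(k)=\lfloor\log_5k\rfloor$, $Q_k=\Lambda_{5^{r(k)}}$ and $m_k=2^{r(k)-r(k_0)}$. The vertices of $\cB$ of level $k$ form the set $B_k=\Z/m_k\times Q_k$. Five edges start at $(t,z)\in B_k$, one of each {\it type}:
\begin{itemize}
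\item for $s=\alpha,\beta,\sigma$, the edge of type $s$ ends at $(t,zs)$;
\item the edge of type $\upsilon$ ends at $(t+1,z\upsilon)$;
\item the edge of type $\tau$ ends at a vertex of $B_{k+1}$ which reduces to $(t,z\tau)$.
\end{itemize}
Each $t\in\Z/m_k$ has one or two lifts $t'\in\Z/m_{k+1}$. We choose the $\tau$-edges so that, for each lift $t'$, at least a third of those starting in $\{t\}\times Q_k$ end in $\{t'\}\times Q_{k+1}$. At most one edge of each type ends at any vertex. So $\cB$ has degree at most $10$, and the types along a reduced path form a reduced word.

Next we define the covering group. Put $\Lambda^{(i)}=\Lambda_{2^i}$ for even $i$ and $\Lambda^{(i)}=\Lambda_{3^i}$ for odd $i$, and let $H=\bigoplus_{i\ge1}\Lambda^{(i)}$. Refine the chain of partial sums to a chain
\[
1=H_0<H_1<H_2<\cdots
\]
in which all indices are $2$ or $3$. Let $i(k)$ be the largest $i$ with $\Lambda^{(1)}\oplus\dots\oplus\Lambda^{(i)}\subset H_k$. Then $i(k)\ge c\sqrt k$, and every large $i$ is the value of $i(k)$ for at least $i$ consecutive $k$. We write
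\[
H_k=\Lambda^{(i(k))}\times\Lambda^{(i(k)-1)}\times H_k',
\]
where $H_k'$ consists of the remaining coordinates. We have $|Q_k|\ge ck^3$ and $|H'_k|\le3^k$. By the Alon-Roichman theorem \cite{AR}, there are therefore elements $h_z\in H_k'$, $z\in Q_k$, such that
\begin{equation}\label{AR}
\frac1{|Q_k|}\sum_{z\in Q_k}\|f(\,\cdot\,h_z)-f\|^2\ge\|f\|^2
\end{equation}
for all $f\in\ell^2(H_k')$ of mean zero.

To the edge of type $s$ starting at $(t,z)\in B_k$ we assign the element $(s,s,h)\in H_k$, where $h=h_z$ if $s=\sigma$ and $h=1$ otherwise. Let $\cR\to\cB$ be the associated covering. Its vertex set is $H\times\cB$, an edge multiplies the first coordinate on the right by its assigned element, and $H$ acts on the left. For $t\in\Z$ put
\[
E_{t,k}=H_k\times\{t\bmod m_k\}\times Q_k\subset\cR.
\]
The edges of each of the types $\alpha,\beta,\sigma$ define a permutation of $E_{t,k}$.

\begin{Lem}\label{graph}
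\begin{enumerate}
\item[(i)] A non-trivial reduced closed path through a vertex of level $k$ has length at least $c\log k$ in $\cB$, and at least $c\sqrt k$ in $\cR$.
\item[(ii)] Every $f\in\ell^2(E_{t,k})$ of mean zero satisfies
$\|f\|\le C\sum_{s=\alpha,\beta,\sigma}\|f\circ s-f\|$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) A closed path in $\cB$ of length less than $k/2$ stays at levels at least $k/2$. So its word of types is trivial modulo $5^{r(k/2)}$, and the first bound follows.

Consider a closed path in $\cR$. If $i(\cdot)$ takes at least three values on its levels, then the path crosses at least $i(k)-1$ levels. Otherwise the values lie in $\{i,i+1\}$ for some $i\ge i(k)-1$. In that case each edge of the path multiplies the $\Lambda^{(i)}$-coordinate by its type. So the word of types is trivial in $\Lambda^{(i)}$, and it has length at least $ci$.

(ii) We argue as for the replacement product (\cite{RVW}). We have $E_{t,k}=H_k'\times\Lambda_q$ for some $q$, and $\alpha,\beta$ act on the second factor only. Let $\bar f$ be the average of $f$ over that factor. The spectral gap gives
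\[
\|f-\bar f\|\le C(\|f\circ\alpha-f\|+\|f\circ\beta-f\|),
\]
and (\ref{AR}) gives
$\|\bar f\|\le\|\bar f\circ\sigma-\bar f\|\le\|f\circ\sigma-f\|+2\|f-\bar f\|$.
\end{proof}

Let $\cB_j$ be the subgraph of $\cB$ spanned by the levels at most $j$, and let $\cR_j$ be the subgraph of $\cR$ spanned by $H_j\times\cB_j$. The top level of $\cR_j$ is connected by (ii) and the $\upsilon$-edges, and every vertex is joined to it by $\tau$-edges. Hence $\cR_j$ is a connected regular $H_j$-covering of $\cB_j$, and $\cR=\bigcup_j\cR_j$ is connected.

The following is proved in the Appendix.
\begin{Prop}\label{label}
For every sufficiently small $\epsilon>0$ and all large $k_0$, the edges of $\cB$ admit a labelling by a finite set $S$ with the following properties. The label of an edge determines its type. A reduced path of length $\lfloor\epsilon\log k\rfloor$ starting at level $k$ is the only path in $\cB$ with its label.
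\end{Prop}
\noindent
We fix such an $\epsilon\le1/100$ and such a labelling, in which every letter of $S$ is used.

\section{A $CAT(0)$-metric on the nerve of the relators}\label{3}
In this section we define the group $\Gamma$ and construct $CAT(0)$-complexes for its finite approximations.

Let $F$ be the free group on $S$ and $T$ its Cayley tree. A {\it sheet} $a$ is a subtree $T_a\subset T$ together with a label-preserving covering $T_a\to\cB$. Given vertices of $T$ and $\cB$, exactly one sheet sends the first to the second. We write $k_a(x)$ for the level of the image of $x\in T_a$. If distinct sheets $a,a'$ contain $x$, then Proposition \ref{label} shows that
\begin{equation}\label{piece}
d(x,y)<\epsilon\log k_a(x)\quad\text{for all }y\in T_a\cap T_{a'}.
\end{equation}
In particular a sheet is determined by its subtree. Its stabilizer $K_a\subset F$ is the deck group of $T_a\to\cB$. Let $N_a\lhd K_a$ be the subgroup corresponding to $\cR$, so that $T_a/N_a\cong\cR$. By Lemma \ref{graph},
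\begin{equation}\label{girth}
d(x,\nu x)\ge c\sqrt{k_a(x)}\quad\text{for }x\in T_a,\ 1\ne\nu\in N_a.
\end{equation}

A {\it $j$-sheet} $b$ is a component $T_b$ of the preimage of $\cB_j$ in a sheet $a$. We then write $b\subset a$ and $k_b=k_a|_{T_b}$. Distinct $j$-sheets in one sheet are disjoint, so (\ref{piece}) also holds for distinct $j$-sheets. Let $K_b$ be the stabilizer of $b$, and put $N_b=K_b\cap N_a$. Then $T_b/N_b\cong\cR_j$ and $K_b/N_b\cong H_j$.

Let $\cN$ be generated by the $N_a$ for all sheets, and $\cN_j$ by the $N_b$ for all $j$-sheets. These are normal subgroups of $F$, and $\cN$ is the increasing union of the $\cN_j$. We define
\[
\Gamma=F/\cN,\qquad\Gamma_j=F/\cN_j.
\]
From now on $j\ge j_0$, where $j_0$ is such that every letter occurs in $\cB_{j_0}$.

Let $W_j$ be the nerve of the family of $j$-sheets. Its vertices are the $j$-sheets. For a vertex $x$ of $T$, the $j$-sheets through $x$ span a finite simplex $\Delta_x$, and $W_j$ is the union of these simplices. For a subtree $T'$ we put $W_j(T')=\bigcup_{x\in T'}\Delta_x$.

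We now define the edge lengths. For a $j$-sheet $b$ and a vertex $x\in T$, let $x_b$ be the nearest point of $T_b$, and put
\[
\rho_b(x)=\sqrt{k_b(x_b)}+d(x,x_b).
\]
For an oriented edge $e$ from $x$ to $y$, put
\[
\theta_b(e)=\tfrac12\bigl(1+\rho_b(x)-\rho_b(y)\bigr).
\]
If $e\subset T_b$, then $\frac14\le\theta_b(e)\le\frac34$. Otherwise $\theta_b(e)$ is $1$ or $0$, according as $e$ points towards $T_b$ or away from it. Reversing $e$ replaces $\theta_b(e)$ by $1-\theta_b(e)$. For $b\ne b'$ we define
\begin{equation}\label{length}
\ell(b,b')^2=\rho_b(x)+\rho_{b'}(x)-2\sum_e\theta_b(e)\theta_{b'}(e),
\end{equation}
where $e$ runs over the edges of $T$, oriented away from $x$. The sum is finite by (\ref{piece}).

The right hand side does not depend on $x$. Indeed, move $x$ across an edge $e$, and write $\theta=\theta_b(e)$ and $\theta'=\theta_{b'}(e)$. The first two terms change by $2-2\theta-2\theta'$. The sum changes by $(1-\theta)(1-\theta')-\theta\theta'=1-\theta-\theta'$.

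To realize these lengths we use the following segments. A segment $J=[v,w]$ in a sheet $a$ is {\it short} if its length is $\lceil4\epsilon\log k_a(v)\rceil$. Its {\it middle edge} is a chosen edge containing its midpoint. By (\ref{piece}), a $j$-sheet which contains the middle edge and one of $v,w$ is contained in $a$.

\begin{Lem}\label{chart}
Let $J=[v,w]$ be short, and let $\mathcal V$ be the set of $j$-sheets meeting $J$. Let $D$ be the union of $J$ and of all pairwise intersections of members of $\mathcal V$. Orient the edges of $D$ away from $v$. For $b\in\mathcal V$ put $\kappa_b=k_b(v_b)$. Then $T_b\cap D$ has at most $\kappa_b^{1/4}$ edges. Moreover there are numbers $h_b\in[\frac12\kappa_b^{1/4},\kappa_b^{1/4}]$ such that the vectors
\[
u_b=\sum_{e\subset D}\theta_b(e)\delta_e+h_b\delta_b\qquad(b\in\mathcal V)
\]
satisfy $\|u_b-u_{b'}\|=\ell(b,b')$. Here the $\delta_e$ and $\delta_b$ are orthonormal.
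\end{Lem}
\begin{proof}
Let $a$ be the sheet in which $J$ is short. The segment $J\cap T_b$ has length at most $5\epsilon\log\kappa_b$. This follows from the definition if $b\subset a$, and from (\ref{piece}) otherwise.

Every point of $T_b\cap D$ outside $J$ lies in $T_b\cap T_{b'}$ for some other $b'\in\mathcal V$. This intersection meets $J$, by the Helly property of subtrees. By (\ref{piece}) it lies within $2\epsilon\log\kappa_b$ of $J\cap T_b$. Thus $T_b\cap D$ lies in the ball of $T_b$ of radius $7\epsilon\log\kappa_b$ about $v_b$. This ball has at most $2\cdot10^{7\epsilon\log\kappa_b}\le\kappa_b^{1/4}$ edges. We may therefore define
\[
h_b^2=\sqrt{\kappa_b}-\sum_{e\subset T_b\cap D}\theta_b(e)^2,
\]
and $h_b$ lies in the required range.

Outside $T_b$, the function $\theta_b$ equals $1$ on $[v,v_b]\subset J$ and vanishes elsewhere. Hence $\|u_b\|^2=\rho_b(v)$. Every edge with $\theta_b(e)\theta_{b'}(e)\ne0$ lies in $D$. So $\langle u_b,u_{b'}\rangle$ is the sum in (\ref{length}) for $x=v$.
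\end{proof}

The vectors $u_b$ are linearly independent, and every vertex of $T$ is the start of a short segment. Hence $\ell$ makes each $\Delta_x$ a non-degenerate Euclidean simplex. Thus $W_j$ is a piecewise Euclidean complex with finitely many shapes, on which $F$ acts by isometries. Lemma \ref{chart} defines a map from $W_j(J)$ to a Euclidean space which is isometric on each simplex. We call it the {\it chart} of $J$.

For each $p\in W_j$, the vertices $x$ with $p\in\Delta_x$ span a subtree. So $W_j$ is obtained by gluing the $\Delta_x$ along the tree $T$, where adjacent simplices are glued along their non-empty common face. By the gluing theorem \cite[II.11.1]{BH}, $W_j$ is a $CAT(0)$-space and every $W_j(T')$ is convex. We use two consequences repeatedly.
\begin{itemize}
\item A path from $\Delta_x$ to $\Delta_y$ meets, in order, the faces $\Delta_z\cap\Delta_{z'}$ given by the edges $zz'$ of $[x,y]$.
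\item If $b\ne p\in\Delta_x$, then the direction from $b$ to $p$ lies in $\Delta_{x_b}$. Indeed the geodesic lies in $W_j([x,x_b])$.
\end{itemize}
We give the link $\Lk(b)$ its length metric. It is a $CAT(1)$-space, obtained by gluing the spherical simplices $\Lk(b,\Delta_x)$ along $T_b$.

\begin{Lem}\label{angle}
Let $v,w\in T_b$ and $k=k_b(v)$. If $d(v,w)\ge k^{1/3}$, then the distance between $\Lk(b,\Delta_v)$ and $\Lk(b,\Delta_w)$ is at least $2\pi$.
\end{Lem}
\begin{proof}
We first show that the distance is at least $k^{-1/4}/6$ when $J=[v,w]$ is short. A path in the link which leaves $W_j(J)$ returns through the face by which it left. This face is convex, so it is enough to consider paths in $W_j(J)$. Hence it is enough to bound from below the angle, in the chart of $J$, between unit vectors
\[
u=\sum_{b'\in\Delta_v\setminus b}\lambda_{b'}(u_{b'}-u_b),\qquad
u'=\sum_{b''\in\Delta_w\setminus b}\lambda'_{b''}(u_{b''}-u_b)
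\]
with non-negative coefficients. Put $\lambda=\sum\lambda_{b'}$.

Write $u=u_1+u_2$, where $u_1$ is the component along $\delta_b$ and the $\delta_e$ with $e\subset T_b$. Write $u'=u_1'+u_2'$ in the same way. By Lemma \ref{chart},
\[
\|u_1\|^2\le(\sqrt k+k^{1/4})\lambda^2\le2\sqrt k\,\lambda^2.
\]
Let $e$ be the middle edge. The sheets $b'$ and $b''$ above lie on opposite sides of $e$. Therefore $u_2\perp u_2'$, $\theta_{b'}(e)=0$ and $\theta_{b''}(e)=1$. So the $e$-coordinate of $u$ is at most $-\lambda/4$, while that of $u'$ is non-negative. We obtain
\[
\|u-u'\|^2\ge\|u_2\|^2+\frac{\lambda^2}{16}
\ge\|u_2\|^2+\frac{\|u_1\|^2}{32\sqrt k}\ge\frac1{32\sqrt k}.
\]

In the general case, $[v,w]$ begins with at least $k^{1/3}/\log k$ consecutive short segments, at levels at most $2k$. A path in the link crosses the simplices over their endpoints in order. Its length is thus at least $k^{1/12}/(8\log k)\ge2\pi$.
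\end{proof}

We need the following elementary fact.
\begin{itemize}
\item[$(*)$] Suppose that a group acts isometrically on a complete $CAT(1)$-space, and that each non-trivial element moves every point by at least $2\pi$. Then the quotient is a complete $CAT(1)$-space.
\end{itemize}
Indeed, a triangle of perimeter less than $2\pi$ lifts to a triangle with the same side lengths, and the projection does not increase distances.

\begin{Prop}\label{Yj}
The quotient $Y_j=W_j/\cN_j$ is a locally finite $CAT(0)$-complex on which $\Gamma_j$ acts properly. We have $K_b\cap\cN_j=N_b$. The projection $W_j\to Y_j$ is a local isometry away from the vertices, and the link at the image of $b$ is $\Lk(b)/N_b$.
\end{Prop}
\begin{proof}
The group $F$ is transitive on the vertices of $W_j$ and has finitely many orbits of simplices. The stabilizer of a simplex of positive dimension preserves a finite subtree of $T$, and so it is trivial. Thus $F$ is the fundamental group of a finite complex of groups whose only non-trivial local group is $K_b$.

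Replace $K_b$ by the finite group $K_b/N_b$. The new complex of groups has fundamental group $\Gamma_j$. Its local developments are unchanged except at the vertex, where the link becomes the finite complex $\Lk(b)/N_b$. By (\ref{girth}), Lemma \ref{angle} and $(*)$, this link is $CAT(1)$. A non-positively curved complex of groups with finitely many shapes is developable, and its universal development is $CAT(0)$ (\cite[III.$\mathcal C$.4.17]{BH}). Here this development is $W_j/\cN_j$, and all assertions follow.
\end{proof}

\section{A proper action of $\Gamma$}\label{4}
In this section we show that $\cR$ embeds into $\Gamma$ and that $\Gamma$ acts properly on a $CAT(0)$-space. The complexes $Y_j$ are not sufficient for the latter, since $H_j$ fixes a vertex and $\Gamma$ does not act on them. We use cones over their quotients.

We begin with a version of Greendlinger's lemma.
\begin{Lem}\label{green}
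Let $n\in\cN_j$ and $p\in\Delta_x$, and suppose that $p\ne np\in\Delta_y$. Then there are a $j$-sheet $b$ and $\nu\in N_b$ such that $[x,y]\cap T_b=[v,w]$, with $v$ nearer to $x$, and
\begin{equation}\label{cut}
d(v,\nu w)<k^{1/3},\qquad d(v,w)\ge2k^{1/3},\qquad\text{where }k=k_b(v).
\end{equation}
In particular $d(x,\nu y)<d(x,y)$. If $j\ge d(x,y)^3+d(x,y)$, then $[v,w]$ is also the intersection of $[x,y]$ with the sheet containing $b$.
\end{Lem}
\begin{proof}
The geodesic $[p,np]$ projects to a closed path in the $CAT(0)$-space $Y_j$, which cannot be a local geodesic. Hence $[p,np]$ contains in its interior a vertex $b$ at which the directions $u,u'$ to $p,np$ satisfy $d(u,\nu u')<\pi$ for some $\nu\in N_b$. Since $d(u,u')\ge\pi$, we have $\nu\ne1$.

These directions lie in $\Delta_v$ and $\Delta_w$, where $v=x_b$ and $w=y_b$. Lemma \ref{angle} gives $d(v,\nu w)<k^{1/3}$. So $w$ has level at least $k/2$, and (\ref{girth}) gives $d(w,\nu w)\ge3k^{1/3}$. This proves (\ref{cut}). As $v\ne w$, we have $[x,y]\cap T_b=[v,w]$. Also
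\[
d(x,\nu y)\le d(x,v)+d(v,\nu w)+d(w,y)<d(x,y).
\]
Finally $k\le d(x,y)^3$. So the part of $[x,y]$ in the sheet containing $b$ has levels at most $d(x,y)^3+d(x,y)$.
\end{proof}

\begin{Prop}\label{embed}
For every sheet $a$, the map $\cR\cong T_a/N_a\to\Gamma$ is an isometric embedding on vertices.
\end{Prop}
\begin{proof}
Let $x,y\in T_a$, and choose $n\in\cN$ minimizing $d(x,ny)$. This minimum is the distance in $\Gamma$. Take $j$ so large that $n\in\cN_j$ and that $[x,y]$ lies in a $j$-sheet $b\subset a$. Then $b\in\Delta_x$ and $nb\in\Delta_{ny}$. If $nb\ne b$, Lemma \ref{green} contradicts the minimality. Hence $n\in K_b\cap\cN_j=N_b\subset N_a$. So the distance in $\cR$ is at most $d(x,ny)$. The opposite inequality is clear.
\end{proof}

Put $L_j=j^{1/4}/6$. For a sheet $a$, let $\lambda_a:W_j\to[0,1]$ be the sum of the barycentric coordinates at the $j$-sheets contained in $a$. Each simplex has at most one such vertex.

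\begin{Lem}\label{cross}
Let $y,z\in T_a$, and suppose that $k=k_a(y)\ge j/2$ and $d(y,z)\ge k^{1/3}/2$. If $p\in\Delta_y$, $p'\in\Delta_z$ and $\lambda_a(p)=0$, then $d(p,p')\ge L_j$.
\end{Lem}
\begin{proof}
We may assume that $d(y,z)=\lceil k^{1/3}/2\rceil$. The levels on $[y,z]$ are then between $k/2$ and $2k$, and $[p,p']$ lies in $W_j([y,z])$.

In a chart, the $\delta_b$-coordinate is $h_b$ times the barycentric coordinate at $b$. Hence $\lambda_a$ is $2(k/2)^{-1/4}$-Lipschitz on each $\Delta_x$ with $x\in[y,z]$. If $\lambda_a$ reaches $1/2$ on $[p,p']$, then $d(p,p')\ge(k/2)^{1/4}/4\ge L_j$.

Suppose that $\lambda_a\le1/2$ on $[p,p']$. Let $[v,w]\subset[y,z]$ be short, with middle edge $e$. In its chart, the $e$-coordinate is at most $\frac34\lambda_a$ on $\Delta_v$ and at least $1-\frac34\lambda_a$ on $\Delta_w$. So the geodesic needs length at least $1/4$ to pass from $\Delta_v$ to $\Delta_w$. There are at least $k^{1/3}/(2\log k)$ consecutive short segments. Hence $d(p,p')\ge k^{1/3}/(8\log k)\ge L_j$.
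\end{proof}

\begin{Prop}\label{systole}
If $n\in\cN$, $p\in W_j$ and $d(p,np)<L_j$, then $n\in\cN_j$.
\end{Prop}
\begin{proof}
Fix $x$ with $p\in\Delta_x$. We use induction on $d(x,nx)$, and may assume that $n\ne1$. Apply Lemma \ref{green} in $W_{j'}$, for a very large $j'$, to an interior point of $\Delta_x$. We obtain a sheet $a$ and $\nu\in N_a$ such that $[x,nx]\cap T_a=[v,w]$ and (\ref{cut}) holds.

Suppose that some $y\in[v,w]$ has level greater than $j$. Then $\lambda_a=0$ on $\Delta_y\subset W_j$. By (\ref{cut}) we have $k_a(y)\le k+d(v,w)\le d(v,w)^3$. So Lemma \ref{cross} applies to $y$ and one of $v,w$. The geodesic $[p,np]$ meets $\Delta_v$, $\Delta_y$ and $\Delta_w$, so it has length at least $L_j$. This is a contradiction. Hence $[v,w]$ lies in a $j$-sheet $b\subset a$. We distinguish two cases.

{\it Case 1: $\nu w\in T_b$.} Then $\nu\in N_b\subset\cN_j$. The geodesic $[p,np]$ contains $b$. This is clear if $b$ is an endpoint. Otherwise the directions from $b$ to $p$ and to $np$ lie in $\Delta_v$ and $\Delta_w$, and Lemma \ref{angle} applies. Since $\nu$ fixes $b$,
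\[
d(p,\nu np)\le d(p,b)+d(b,np)=d(p,np)<L_j.
\]
Also $d(x,\nu nx)<d(x,nx)$. By induction $\nu n\in\cN_j$, and so $n\in\cN_j$.

{\it Case 2: $\nu w\notin T_b$.} Then $[v,\nu w]$ contains a vertex of level greater than $j$. By (\ref{cut}), both $v$ and $w$ have level at least $j/2$. Suppose that $v\ne x$, and let $v'\notin T_a$ be the vertex before $v$ on $[x,nx]$. The geodesic $[p,np]$ meets $\Delta_{v'}\cap\Delta_v$, where $\lambda_a=0$, and it meets $\Delta_w$. This contradicts Lemma \ref{cross}. Thus $v=x$, and in the same way $w=nx$. Now $x$ and $nx$ both lie in $T_b$. Proposition \ref{embed} gives $n\in N_a$. As $n$ preserves $b$, we get $n\in N_b\subset\cN_j$.
\end{proof}

\begin{Prop}\label{proper}
The group $\Gamma$ acts properly on a complete separable $CAT(0)$-space.
\end{Prop}
\begin{proof}
By Proposition \ref{systole}, each non-trivial element of $\cN/\cN_j$ moves every point of $Y_j$ by at least $L_j$. The group $\Gamma$ acts properly on the quotient $Z_j=W_j/\cN$. By $(*)$, $Z_j$ becomes $CAT(1)$ when its metric is multiplied by $2\pi/L_j$. So the Euclidean cone $C_j$ over the rescaled space is a complete separable $CAT(0)$-space (\cite[II.3.14]{BH}), and $\Gamma$ acts on it.

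Let $b_0$ be a $j$-sheet which has level $k_0$ at $1\in T$, and let $o_j$ be its image in $Z_j$. For $s\in S$, there is a $j$-sheet $b$ which contains the edge $[1,s]$ at levels at most $j_0$. By (\ref{length}), both $\ell(b_0,b)^2$ and $\ell(b,sb_0)^2$ are at most $2\sqrt{j_0}$. Hence $d(o_j,\gamma o_j)\le C_0|\gamma|$ for all $\gamma\in\Gamma$, where $C_0$ does not depend on $j$.

Let $y_j\in C_j$ be the point over $o_j$ at radius $L_j/2\pi$. Then
\[
d(y_j,\gamma y_j)\le C_0|\gamma|\ \text{ for all }\gamma,\qquad
d(y_j,\gamma y_j)=L_j/\pi\ \text{ for all but finitely many }\gamma.
\]
Choose $j_i$ with $L_{j_i}\ge4^i$. Consider the space of sequences $(x_i)\in\prod_iC_{j_i}$ with $\sum_i4^{-i}d(x_i,y_{j_i})^2<\infty$, endowed with the corresponding $\ell^2$-metric. It is a complete separable $CAT(0)$-space. The first estimate shows that $\Gamma$ acts on it. The second shows that the action is proper.
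\end{proof}

\section{The coarse assembly map of a half-plane of expanders}\label{5}
In this section we define $X$ and find an element in the kernel of $\mu(X)$.

Put $G=\Gamma\times\Z$, and regard $\cR$ as a subset of $\Gamma$ by Proposition \ref{embed}. We define
\[
X=\bigsqcup_{t\in\Z,\ k\ge k_0}X_{t,k}\subset G,\qquad X_{t,k}=E_{t,k}\times\{t\}.
\]
Since $m_{k_0}=1$, the set $E_{t,k_0}$ does not depend on $t$. Fix a point $x_0$ in it. The map $t\mapsto(x_0,t)$ embeds $\Z$ into $X$. Let $\zeta\in KX_1(X)$ be the image of a generator of $KX_1(\Z)\cong\Z$.

\begin{Prop}\label{vanish}
We have $\mu(X)(\zeta)=0$.
\end{Prop}
\begin{proof}
We work in the uniform Roe algebra $C^*_u(X)\subset B(\ell^2(X))$. It maps to $C^*X$ by tensoring with a projection of rank one. Let $\xi_{t,k}$ be the normalized characteristic function of $X_{t,k}$. Let $P$ be the projection onto the closed span of all $\xi_{t,k}$, and let $P_0$ be the projection onto the closed span of the $\xi_{t,k_0}$.

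The Laplacian defined by the edges of types $\alpha,\beta,\sigma$ has finite propagation. By Lemma \ref{graph}(ii), its kernel projection is $P$ and $0$ is isolated in its spectrum. So $P\in C^*_u(X)$.

The $\upsilon$-edges give bijections $X_{t,k}\to X_{t+1,k}$ of bounded displacement. Compressing by $P$, we obtain $U\in C^*_u(X)$ with
\[
U\xi_{t,k}=\xi_{t+1,k},\qquad U^*U=UU^*=P.
\]
The $\tau$-edges inject at least a third of $X_{t,k}$ into $X_{t,k+1}$, and $|X_{t,k+1}|\le C|X_{t,k}|$. The compression of this partial translation by $P$ therefore sends $\xi_{t,k}$ to $c_{t,k}\xi_{t,k+1}$, with $c\le c_{t,k}\le1$. So its polar part $V$ lies in $C^*_u(X)$, and
\[
V\xi_{t,k}=\xi_{t,k+1},\qquad V^*V=P,\qquad VV^*=P-P_0,\qquad VUV^*=U(P-P_0).
\]
In $K_1(C^*_u(X))$ we thus have
\[
[U+1-P]=[U(P-P_0)+1-(P-P_0)].
\]
Since $U$ commutes with $P_0$, it follows that $[UP_0+1-P_0]=0$.

The map $\mu(\Z)$ sends a generator to the class of the bilateral shift, up to sign. The isometry $\delta_t\mapsto\xi_{t,k_0}$ covers $t\mapsto(x_0,t)$ and carries the shift to $UP_0$. The assertion follows by naturality.
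\end{proof}

\begin{Prop}\label{survive}
The class $\zeta$ has infinite order.
\end{Prop}
\begin{proof}
Let $\widetilde\cB$ be the covering of $\cB$ with vertex set $\cB\times\Z$ in which the $\upsilon$-edges raise the second coordinate by one and all other edges preserve it. It is connected, because $m_{k_0}=1$. Let $\pi:\cR\to\cB$ be the projection.

We claim that $(x,t)\mapsto(\pi x,t)$ is a coarse map $X\to\widetilde\cB$. It is finite-to-one, and hence proper. Let $(x,t),(y,t')\in X$ be at distance at most $d$, and suppose that the level $k$ of $x$ is so large that $m_{k-d}>2d$. Join $x$ to $y$ in $\cR$ by a path of length at most $d$, and let $l$ be its signed number of $\upsilon$-edges. By the definition of $X$ we have $t'\equiv t+l\pmod{m_{k-d}}$, and so $t'=t+l$. Thus the path defines a path in $\widetilde\cB$ from $(\pi x,t)$ to $(\pi y,t')$. The images of the remaining pairs at distance at most $d$ lie in finitely many $\Z$-orbits. This proves the claim.

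It now suffices to show that the line $\{\pi x_0\}\times\Z$ has infinite order in
\[
KX_1(\widetilde\cB)=\varinjlim_dK_1(P_d(\widetilde\cB)),
\]
where $P_d$ is the Rips complex. Let $d$ be so large that consecutive points of the line are joined by paths of length at most $d$ within level $k_0$. By Lemma \ref{graph}(i), there is $k_1\ge k_0$ such that all cycles of length at most $3d$ in $\widetilde\cB$ lie at levels at most $k_1$.

Let $\omega$ be the $1$-cochain on $\widetilde\cB$ which equals $1$ on the $\upsilon$-edges from $t=0$ to $t=1$ at levels at most $k_1$, and $0$ on all other edges. It has finite support. At levels at most $k_1$, it is the coboundary of the characteristic function of $\{t\ge1\}$. So it vanishes on every closed path of length at most $3d$.

Summing $\omega$ along paths of length at most $d$ therefore defines a finitely supported integral $1$-cocycle on $P_d(\widetilde\cB)$. Its sum along the line is $1$. It is represented by a map to the circle which is constant outside a compact set. The associated class in $K^1(P_d(\widetilde\cB))$ pairs with the line to $\pm1$. Hence no non-zero multiple of the line vanishes at any stage of the limit.
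\end{proof}

\section{Proof of Theorem \ref{main}}\label{6}
It remains to embed $X$ into a proper $CAT(0)$-space and to pass from $X$ to coefficients. Put $\mathcal E=\bigcup_{t,k}E_{t,k}$, with the metric of $\cR$. It has finitely many points of each level, and $X\subset\mathcal E\times\Z$.

\begin{Prop}\label{cone}
The space $\mathcal E$ embeds coarsely into a product of two proper $CAT(0)$-spaces of dimension two.
\end{Prop}
\begin{proof}
Give each edge of $\cR$ starting at level $k$ the length $2\pi/(c\sqrt k)$, with $c$ as in Lemma \ref{graph}(i). Then every cycle has length at least $2\pi$. For $4^{n+2}\ge k_0$, let $O_n$ be the ball of radius $2^{n+2}$ about the apex of the Euclidean cone over the metric graph $\cR_{4^{n+2}}$. It is a compact $CAT(0)$-space. For $i=0,1$, let $M_i$ be obtained from the ray $[0,\infty)$ by attaching the apex of $O_n$ at the point $n$, for all such $n\equiv i\pmod2$. This is a proper $CAT(0)$-space of dimension two.

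Let $\chi_n$ be the piecewise linear function which equals $1$ on $[4^n,4^{n+1}]$ and vanishes outside $I_n=[4^n/2,\,8\cdot4^n)$. For $x\in\mathcal E$ of level $k$, there is a unique $n\equiv i\pmod 2$ with $k\in I_n$. Let $f_i(x)\in O_n\subset M_i$ be the point over $x$ at radius $\chi_n(k)\sqrt k$. We show that $f=(f_0,f_1)$ is a coarse embedding. For a given $R\ge1$, it suffices to consider pairs $x,y$ for which the level $k$ of $x$ is large.

Suppose that $d(x,y)\le R$. The functions $\chi_n(k)\sqrt k$ are uniformly Lipschitz in $k$. If both levels lie in the same $I_n$, then the radii of $f_i(x)$ and $f_i(y)$ differ by at most $CR$, and their angle is at most $CR/\sqrt k$. Otherwise both radii are at most $CR$, and the two apexes are at distance $2$. In either case $d(f(x),f(y))\le CR$.

Conversely, suppose that $d(f(x),f(y))\le R$. Choose $n$ with $\chi_n(k)=1$, and let $i$ be its parity. Then $f_i(x)$ has radius $\sqrt k$. So $f_i(y)$ also lies in $O_n$, at an angle at most $2R/\sqrt k$ from $f_i(x)$. Every edge of $\cR_{4^{n+2}}$ has length at least $1/(C\sqrt k)$. Hence $x$ and $y$ are joined by a path with at most $CR$ edges.
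\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G=\Gamma\times\Z$ acts properly on the product of $\R$ and the space of Proposition \ref{proper}. This proves (i). By Proposition \ref{cone}, $X$ embeds coarsely into $M_0\times M_1\times\R$, which proves (ii). Propositions \ref{vanish} and \ref{survive} prove (iii).

For (iv), we use the following results of Skandalis, Tu and Yu \cite[Sections 3 and 4]{STY}. The map $\mu(X)$ is the Baum-Connes assembly map of the coarse groupoid of $X$ with coefficients in $\ell^\infty(X,\mathcal K)$. The coarse groupoid of $G$ is $\beta G\rtimes G$, and that of $X$ is its reduction to the closure of $X$. By Morita invariance, $\mu(X)$ is thus identified with $\mu_{G,A_X}$. Here $A_X\subset\ell^\infty(G,\mathcal K)$ is the closure of the functions supported in a bounded neighbourhood of $X$, with the action by right translations.

The source and the target of $\mu_{G,A_X}$ are inductive limits over the separable invariant subalgebras $A\subset A_X$. So for a large enough $A$, the class $\zeta$ comes from a class in $K_1^{top}(G;A)$ which lies in the kernel of $\mu_{G,A}$. This class has infinite order, because $\zeta$ does. Finally, a $\gamma$-element would make $\mu_{G,A}$ split injective for every separable $A$ (see \cite{Kas} and \cite{KS03}).
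\end{proof}

\appendix
\section{The labelling}
In this appendix we prove Proposition \ref{label}. The method is that of \cite{Osa}, adapted to a connected graph.

\begin{proof}[Proof of Proposition \ref{label}]
Let $V_n$ be the set of vertices of $\cB$ whose level $k$ satisfies $\lfloor\epsilon\log k\rfloor=n$. Let $\Theta_n$ be the subgraph spanned by $V_{n-1}\cup V_n\cup V_{n+1}$. For large $k_0$ it is empty unless $n\ge2$. Since $|B_k|\le k^4$, there is $M$ such that $\Theta_n$ has at most $M^n$ vertices for all $n$. If $\epsilon$ is small, Lemma \ref{graph}(i) shows that reduced paths of length at most $n$ in $\Theta_n$ are injective.

We colour the vertices of $\Theta_2,\Theta_3,\dots$ in turn with $N$ colours, treating the graphs as disjoint. Given the earlier colourings, colour $\Theta_n$ uniformly at random, and consider the following bad events.
\begin{itemize}
\item An event of size $l<n$: a given reduced path of length $l$ in $\Theta_n$ has the same sequence of colours as a given reduced path of length $l$ in $\Theta_l$.
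\item An event of size $n$: two given reduced paths of length $n$ in $\Theta_n$, whose $i$-th vertices differ for every $i$, have the same sequence of colours.
\end{itemize}
An event of size $l$ has probability at most $N^{-l/2}$. For the second kind, note that the required equalities divide at least $n+1$ vertices into classes with at least two elements each. An event of size $l$ involves at most $4l$ vertices of $\Theta_n$, and each vertex is involved in at most $2(l+1)(100M)^l\le(400M)^l$ events of size $l$.

Give each event of size $l$ the weight $w=N^{-l/4}$. For large $N$, independent of $n$, the product of $1-w$ over the events involving a fixed vertex is at least $1/2$, and $N^{-l/4}2^{-4l}\ge N^{-l/2}$. By the Lov\'asz local lemma (\cite[Lemma 5.1.1]{AS}), some colouring of $\Theta_n$ avoids all bad events.

For a vertex of $V_n$, record $n\bmod3$ and its colours in $\Theta_{n-1},\Theta_n,\Theta_{n+1}$, in this order. Label each edge by its type and by the records of its two endpoints. This uses finitely many labels.

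Let $p$ be a reduced path of length $n$ starting in $V_n$. It lies in $\Theta_n$. Let $p'$ have the same label and start in $V_{n'}$. The index of $V_n$ changes by at most one along an edge, and the labels record it modulo $3$. Hence $p'$ lies in $\Theta_{n'}$, where it has the same sequence of colours as $p$ has in $\Theta_n$. Since no event of the first kind occurs, $n'=n$. Since no event of the second kind occurs, the $i$-th vertices of $p$ and $p'$ agree for some $i$. The two paths have the same types, and so $p=p'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF}
Vadim Alekseev, Martin Finn-Sell,
Controlled analytic properties and the Baum-Connes conjecture.
preprint, 2026, arXiv:2611.36244.

\bibitem{AR}
Noga Alon, Yuval Roichman,
Random Cayley graphs and expanders.
Random Structures Algorithms 5 (1994), 271--284.

\bibitem{AS}
Noga Alon, Joel H. Spencer,
The probabilistic method. Fourth edition, Wiley, 2016.

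\bibitem{BV}
Jean Bourgain, P\'eter P. Varj\'u,
Expansion in $SL_d(\Z/q\Z)$, $q$ arbitrary.
Invent. Math. 188 (2012), 151--173.

\bibitem{BH}
Martin R. Bridson, Andr\'e Haefliger,
Metric spaces of non-positive curvature.
Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{FO}
Tomohiro Fukaya, Shin-ichi Oguni,
The coarse Baum-Connes conjecture for Busemann non-positively curved spaces.
arXiv:1304.3224.

\bibitem{GWY}
Sherry Gong, Jianchao Wu, Guoliang Yu,
The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert-Hadamard spaces.
Geom. Funct. Anal. 31 (2021), 206--267.

\bibitem{Gro}
Mikhail Gromov,
Random walk in random groups.
Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem{Gui}
Huaitao Gui,
Graphical C(3)-T(6) implies CAT(0).
preprint, 2026, arXiv:2601.09751.

\bibitem{HK}
Nigel Higson, Gennadi Kasparov,
$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space.
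Invent. Math. 144 (2001), 23--74.

\bibitem{HLS}
Nigel Higson, Vincent Lafforgue, Georges Skandalis,
Counterexamples to the Baum-Connes conjecture.
Geom. Funct. Anal. 12 (2002), 330--354.

\bibitem{HR}
Nigel Higson, John Roe,
On the coarse Baum-Connes conjecture.
Novikov conjectures, index theorems and rigidity, Vol. 2, 227--254,
London Math. Soc. Lecture Note Ser. 227, 1995.

\bibitem{JS}
Tadeusz Januszkiewicz, Jacek \'Swi\k{a}tkowski,
Simplicial nonpositive curvature.
Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

\bibitem{Kas}
Gennadi Kasparov,
Equivariant $KK$-theory and the Novikov conjecture.
Invent. Math. 91 (1988), 147--201.

\bibitem{KS91}
Gennadi Kasparov, Georges Skandalis,
Groups acting on buildings, operator $K$-theory, and Novikov's conjecture.
K-Theory 4 (1991), 303--337.

\bibitem{KS03}
Gennadi Kasparov, Georges Skandalis,
Groups acting properly on ``bolic'' spaces and the Novikov conjecture.
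Ann. of Math. 158 (2003), 165--206.

\bibitem{Kon}
Takefumi Kondo,
CAT(0) spaces and expanders.
Math. Z. 271 (2012), 343--355.

\bibitem{O1}
OpenAI,
A counterexample to the coarse Novikov conjecture.
preprint, 2026, github.com/openai/math.

\bibitem{O2}
OpenAI,
A torsion-free counterexample to reduced Baum-Connes injectivity.
preprint, 2026, github.com/openai/math.

\bibitem{Osa}
Damian Osajda,
Small cancellation labellings of some infinite graphs and applications.
Acta Math. 225 (2020), 159--191.

\bibitem{OP}
Damian Osajda, Tomasz Prytu{\l}a,
Classifying spaces for families of subgroups for systolic groups.
Groups Geom. Dyn. 12 (2018), 1005--1060.

\bibitem{RVW}
Omer Reingold, Salil Vadhan, Avi Wigderson,
Entropy waves, the zig-zag graph product, and new constant-degree expanders.
Ann. of Math. 155 (2002), 157--187.

\bibitem{SW}
Lin Shan, Qin Wang,
The coarse geometric Novikov conjecture for subspaces of non-positively curved manifolds.
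J. Funct. Anal. 248 (2007), 448--471.

\bibitem{STY}
Georges Skandalis, Jean-Louis Tu, Guoliang Yu,
The coarse Baum-Connes conjecture and groupoids.
Topology 41 (2002), 807--834.

\bibitem{TW}
Chao Tong, Xianjin Wang,
$\ell^p$-Busemann space and the coarse Novikov conjecture.
preprint, 2026, arXiv:2611.19678.

\end{thebibliography}
\end{document}
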